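\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Theorem}{Theorem}
\newtheorem{Example}{Example}
\newtheorem{Remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathsf{A}}
\newcommand{\dv}{\mathsf{v}}
\newcommand{\dw}{\mathsf{w}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Cq}{\mathbb{C}^{\times}_{q}}
\DeclareMathOperator{\Hom}{Hom}
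\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}

\title{On curve counts in Coulomb branches and the vertex functions of quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We define $K$-theoretic counts of rational curves through a very general point of the deformed Coulomb branch of any quiver without loops. No symplectic resolution is needed. We prove that their generating function is a contour integral of the Mellin--Barnes integrand for the vertex function of the Nakajima variety of the same quiver, with K\"ahler and equivariant parameters exchanged. This is a form of 3d mirror symmetry for all such quivers, at $\hbar=q^{m+1}$ for every $m\geq1$ and at K\"ahler parameters in $q^{\Z}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $Q$ be a quiver without loops, with dimension vector $\dv$ and framing vector $\dw\neq0$. These data determine a Nakajima variety $X$ and a Coulomb branch \cite{BFN}. The vertex function of $X$ is a $K$-theoretic count of quasimaps \cite{O}. It depends on K\"ahler parameters $z$, equivariant parameters $a$, and two further parameters $\hbar$ and $q$. According to 3d mirror symmetry, as formulated by Aganagic and Okounkov \cite{AO}, curve counts in the Coulomb branch should solve the same $q$-difference equations, with $z$ and $a$ exchanged.

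This is known for hypertoric varieties \cite{SZ}, for cotangent bundles of full flag varieties \cite{Dflag}, and for bow varieties of finite type $A$ \cite{BD}. The last result is proved by reduction to full flags, and the embeddings of \cite{D,BR} supply one of the two reduction steps. In all of these cases the resolved Coulomb branch is a smooth GIT quotient to which quasimap theory applies. A general Coulomb branch has no symplectic resolution, and even the definition of its curve counts is an obstacle, see \cite{BD} section 1.1 and \cite{Ag} section 3.5.4. In this paper we define such a count and compute it.

\subsection{Curves in Coulomb branches}

Let $G$ be the gauge group, let $\bA$ be the torus scaling the arrows and the framing vectors, and let $\M$ be the Coulomb branch for the group $G\times\bA$. Write $\dim\M=2r$. The quotient of $\M$ by the dual torus $\bA^\vee$ is the total space of the usual deformation of the Coulomb branch of $G$. So a map to $\M$, twisted by a cocharacter $k$ of $\bA^\vee$, plays the role of a quasimap of degree $k$ to that deformation.

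Vertex functions are normally evaluated at torus fixed points, which may be singular points of the Coulomb branch. We use a very general base point $o\in\M$ instead. For $m\geq1$ and $\lambda\in\Z^{Q_0}$, the triple $(m,\lambda,k)$ defines a one-parameter group $\sigma$ acting on $\M$. Put
$$
\cQ_{m,\lambda,k}=\Big\{f:\mathbb{A}^1\to\M\ \Big|\ \lim_{t\to\infty}\sigma(t)^{-1}f(t)=o\Big\}.
$$
This is an affine scheme with an action of $\Cq$. Let $\cQ^\reg_{m,\lambda,k}$ be the open set of curves that avoid the singularities of $\M$.

\begin{Theorem}[Proposition \ref{smooth} and Theorem \ref{main}]
The scheme $\cQ^\reg_{m,\lambda,k}$ is empty or smooth of pure dimension $mr$, and its complement has dimension at most $mr-2$. Its canonical bundle has a natural equivariant square root, whose direct image $\hat\cO$ on $\cQ_{m,\lambda,k}$ is coherent and Cohen--Macaulay.
\end{Theorem}

The sheaf $\hat\cO$ takes the place of the symmetrized virtual structure sheaf. With $\ch$ denoting the $\Cq$-character, our count is
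\begin{equation}\label{count}
V^!_{m,\lambda}(a)=\sum_k\big(-q^{(m+1)/2}\big)^{|k|}a^k\,\ch H^0(\cQ_{m,\lambda,k},\hat\cO).
\end{equation}

\subsection{Vertex functions}

The vertex function of $X$ is given by Mellin--Barnes integrals of $x^{\log z/\log q}\,\Phi(x)$, where $x$ lies in a maximal torus of $G$ and $\Phi$ is the explicit product (\ref{Phi}), see \cite{AFO,AOBethe}. Our main result says that the same integrand counts curves in the Coulomb branch.

\begin{Theorem}[Theorem \ref{main}]\label{intro2}
For every quiver without loops, every $m\geq1$, and every $\lambda\in\Z^{Q_0}$,
$$
V^!_{m,\lambda}(a)=C_m\oint x^{\log z/\log q}\,\Phi(x)\prod_{i,j}\frac{dx_{i,j}}{2\pi\sqrt{-1}\,x_{i,j}}\qquad\text{at}\quad\hbar=q^{m+1},\quad z=q^{-\lambda}.
$$
The contour is $|x_{i,1}|\ll|x_{i,2}|\ll\cdots$ at each vertex $i$, and $C_m$ is an explicit factor independent of $\lambda$ and $a$.
\end{Theorem}

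On the left, $a$ records the degree of a curve and $\lambda$ specifies an equivariant twist. On the right, $a$ is an equivariant parameter and $\lambda$ specifies the K\"ahler parameters. This is the exchange predicted by mirror symmetry. The theorem covers wild quivers and all generalized affine Grassmannian slices of type $ADE$. One example is the closure of the minimal nilpotent orbit of $E_8$, which has no symplectic resolution.

Suppose that $X$ has an isolated fixed point at which each tautological bundle has distinct weights. This holds for every quiver when $\dw\geq\dv$, and for cotangent bundles of partial flag varieties. Then $V^!$ is a leading residue of the vertex function, and it satisfies all of its $q$-difference equations in $z$ and $a$ (Corollary \ref{residue}).

We do not prove the full conjecture of \cite{AO}. A general base point confines $(\hbar,z)$ to the lattice above. It also yields one solution of the difference equations, so we obtain no statement about elliptic stable envelopes.

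For quivers outside type $A$, the closest work we know of is \cite{DKK}. There a specialization of the vertex function is compared with characters of modules over the quantized Coulomb branch, and no curves in the Coulomb branch are counted. Theorem \ref{intro2} may also be viewed as an analog, for spaces of curves, of the monopole formula of \cite{CHZ}.

In section \ref{curves} we describe a curve in $\M$ as a spectral curve together with a rational function on it. In sections \ref{higgs} and \ref{proof} we obtain $\hat\cO$ from the cohomology of a vector bundle on a stack of Higgs bundles. Localization on the central Hitchin fiber gives the integral, and the Abel map on nodal spectral curves gives the curves. The choice of vector bundle comes from the idea that exterior powers of the Dirac--Higgs bundle are Fourier--Mukai dual to Lagrangians, due to Hitchin \cite{Hi} and Gaiotto \cite{Ga}. Deducing the Cohen--Macaulay property from a bound on the support follows Mumford's argument for abelian varieties, as adapted to compactified Jacobians by Arinkin \cite{Ar}.

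\section{Review of Coulomb branches}

\subsection{Definition}

We assume that all $\dv_i>0$. Add to $Q$ a vertex $0$ and $\dw_i$ arrows $0\to i$. Let $E$ be the set of all arrows, written $e:e^-\to e^+$. Put $V_0=\C$, $V_i=\C^{\dv_i}$, and
$$
N=\bigoplus_{e\in E}\Hom(V_{e^-},V_{e^+}),\qquad G=\prod_{i\in Q_0}GL(V_i),\qquad\bA=(\C^\times)^E.
$$
Let $T\subset G$ be the diagonal torus, $W$ the Weyl group, and $\ft$ the Lie algebra of $T\times\bA$. So $r=\dim\ft=|\dv|+|E|$. We use coordinates $x_{i,j},a_e$ on $T\times\bA$ and $y_{i,j},\mu_e$ on $\ft$, with $x_{0,1}=1$ and $y_{0,1}=0$. The letter $\alpha$ runs over the roots of $G$. The letter $\chi$ runs over the weights of $N$, written multiplicatively or additively as
$$
a_e\,x_{e^+,j}/x_{e^-,l}\qquad\text{or}\qquad\mu_e+y_{e^+,j}-y_{e^-,l}.
$$
For $\xi\in\ft$, let $c(\xi)$ be the dimension of the span of the weights and roots that vanish at $\xi$.

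Let $\M$ be the Coulomb branch of $(G\times\bA,N)$. It is a normal affine variety of dimension $2r$ with a map $\varpi:\M\to\ft/W$. We use the following facts from sections 3--6 of \cite{BFN}. The description of pure gauge theory in (C2) is due to \cite{BFM}.
\begin{enumerate}
\item[(C1)] \'Etale locally on the base near $\xi$, $\M$ is the Coulomb branch of the centralizer of $\xi$ acting on $N^\xi$. The Coulomb branch of a product is the product of the Coulomb branches.
\item[(C2)] Away from the hyperplanes $\chi=0$, $\M$ is the Coulomb branch of $(G\times\bA,0)$. It parametrizes monic polynomials $P_i(y)=\prod_j(y-y_{i,j})$, units $u_i\in(\C[y]/P_i)^\times$, and pairs $(\mu_e,u_e)\in\C\times\C^\times$. Put $u_{i,j}=u_i(y_{i,j})$. Then $u=(u_{i,j},u_e)$ is a point of the torus dual to $T\times\bA$.
\item[(C3)] Near a point where one weight $\chi$ vanishes and $c=1$, the functions on $\M$ are generated over the base by $\chi^{\max(0,-\langle\chi,\nu\rangle)}u^\nu$, for cocharacters $\nu$ of $T\times\bA$.
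\item[(C4)] The smooth locus of $\M$ is symplectic, with volume form
$$
\Omega=\bigwedge_{i,j}(dy_{i,j}\wedge d\log u_{i,j})\wedge\bigwedge_e(d\mu_e\wedge d\log u_e).
$$
\end{enumerate}
Let $\M^\circ\subset\M$ be the locus where $c=0$. There $(y,\mu,u)$ are \'etale coordinates.

\subsection{Criterion for smoothness}

\begin{Lemma}\label{c2}
$\M$ is smooth over the locus $c\leq2$.
\end{Lemma}
\begin{proof}
Each weight involves exactly one $\mu_e$, with coefficient $1$, and any three distinct weights are linearly independent. So at most two weights vanish at $\xi$. If two do, then any root vanishing at $\xi$ is their difference. Since $Q$ has no loops, after an automorphism of the centralizer the theory in (C1) is a pure gauge theory times either $(GL_2,\C^2)$ or at most two copies of $(\C^\times,\C)$.

The Coulomb branch of a pure gauge theory is smooth, and that of $(\C^\times,\C)$ is $\C^2$. By \cite{BFN2} Theorem 3.10, that of $(GL_2,\C^2)$ consists of polynomials satisfying $AD-BC=y$, with $A$ monic of degree $2$ and $\deg B,\deg C<2$. At a singular point, some nonzero functional on $\C[y]/A$ would kill the ideal $(B,C,D)$. Then $A,B,C,D$ would have a common root, which would be a double root of $y$.
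\end{proof}

\subsection{Torus action}

Fix $m\geq1$, $\lambda\in\Z^{Q_0}$, and $k\in\Z^E$. The homological grading and the grading by $\pi_1(G\times\bA)$ give an action $\sigma$ of $\C^\times$ on $\M$ with
$$
\sigma(t)(y_{i,j},\mu_e,u_{i,j},u_e)=(t^my_{i,j},\,t^m\mu_e,\,t^{\lambda_i}u_{i,j},\,t^{k_e}u_e).
$$
It scales $\Omega$ by $t^{mr}$.

\section{The space of curves}\label{curves}

\subsection{Notations}

Fix $o\in\M^\circ$, with coordinates $(y^\circ,\mu^\circ,u^\circ)$, and write $\cQ=\cQ_{m,\lambda,k}$. If $g\in\C[\M]$ has $\sigma$-degree $d$, then $g(f(t))$ is a polynomial of degree at most $d$ whose coefficient of $t^d$ is $g(o)$. So $\cQ$ is an affine scheme of finite type. We let $\Cq$ act so that the coefficient of $t^{-j}$ in $\sigma(t)^{-1}f(t)$ has weight $q^j$.

Let $B$ be the space of polynomial maps $b:\mathbb{A}^1\to\ft/W$ with $t^{-m}b(t)\to\varpi(o)$ as $t\to\infty$. It is an affine space with
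$$
\dim B=mr+\delta,\qquad\delta=m\sum_{i\in Q_0}\binom{\dv_i}{2}.
$$
The ring $\C[B]$ is positively graded, and the origin $0\in B$ is the map $t^m\varpi(o)$. Composition with $\varpi$ gives a map $\cQ\to B$.

A point $b\in B$ consists of polynomials $P_i(t,y)$ and $\mu_e(t)$. Let $\Sigma_i$ be the curve $P_i=0$ in the total space of $\cO_{\mathbb{P}^1}(m)$, and put $\Sigma=\bigsqcup_i\Sigma_i$. Each $\Sigma_i$ is reduced and connected. Over $t=\infty$ it is \'etale, with points $\infty_{i,j}$ at which $y\sim y^\circ_{i,j}t^m$. Every irreducible component contains one of these points.

\begin{Definition}
We call $b$ \emph{simple} if $c(b(t))\leq1$ for all $t$, the polynomial $\prod_\chi\chi(b(t))$ has simple zeros, and $\prod_\alpha\alpha(b(t))$ has zeros of order at most $2$.
\end{Definition}

Simple points form an open subset of $B$. Their spectral curves have at worst nodes.

\subsection{A dimension estimate}

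\begin{Definition}
An \emph{admissible curve} is a rational map $f:\mathbb{A}^1\dashrightarrow\M^\circ$ such that $b=\varpi f$ is polynomial, $f$ is regular wherever $c(b(t))=0$, and $\sigma(t)^{-1}f(t)$ has a limit in $\M^\circ$ as $t\to\infty$. This limit is its base point. Its \emph{defect} is $0$ if $b$ is simple, $2$ if $c(b(t))\geq3$ for some $t$, and $1$ otherwise.
\end{Definition}

Every point of $\cQ$ is an admissible curve. In general the coordinates $u$ of an admissible curve may have arbitrary zeros and poles where $c>0$.

\begin{Proposition}\label{dim}
For very general $o$, the admissible curves with base point $o$ and defect $\kappa$ form a countable union of families of dimension at most $mr-\kappa$.
\end{Proposition}
\begin{proof}
Let the base point vary. An admissible curve is given by $b$ and by elements $u_i\in\C(t)[y]/P_i$ and $u_e\in\C(t)$. So these curves form a countable union of constructible sets. We may discard those sets whose base points are not dense in $\M^\circ$. By Noetherian induction, it suffices to prove
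$$
\dim S\leq2r+mr-\kappa
$$
for a smooth irreducible family $S$ of distinct curves of defect $\kappa$ whose base point map is smooth. After shrinking $S$ and passing to an \'etale cover, the points with $c>0$ are disjoint sections $t_l(s)$, and the orders of all weights and roots along them are constant. Let $F:S\times\mathbb{A}^1\dashrightarrow\M^\circ$ be the universal map.

We first bound the order of $F^*\Omega$ along $w=t-t_l(s)=0$. On a local cover $w=\tau^n$, the functions $y,\mu$ are regular, and each coordinate of $u$ is a power of $\tau$ times a unit. The Galois group acts on them through a cyclic subgroup of $W$. It preserves the space of linear forms on $\ft$ that vanish along $\tau=0$, and this space has dimension at least $c$. Choose an eigenbasis $\ell_1,\dots,\ell_r$ of $\ft^*$ containing a basis of this space. Up to a constant,
$$
F^*\Omega=\bigwedge_j(d\ell_j\wedge\eta_j),
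$$
where the $\eta_j$ are the dual components of $d\log u$. Each factor is a Galois invariant logarithmic form, so it descends to a section of $\Omega^2(\log w)$. If $\ell_j$ vanishes along $\tau=0$, the factor is divisible by $\tau$ as a logarithmic form, and hence by $w$. If $\ell_j$ vanishes to order greater than $n$ in $\tau$, the factor is divisible by $w^2$.

Hence $F^*\Omega$ is regular along $w=0$, and vanishes there to order at least $c-1$. It also vanishes if $c=1$ and $b$ fails to be simple at $t_l$, since we can take the offending weight or root as $\ell_1$. The total order of vanishing is therefore at least $\kappa$.

Now take a general $s\in S$, with curve $f$. The tangent space $T_sS$ injects into the space of rational sections of $f^*T\M^\circ$. Let $\mathcal{V}$ be the vector bundle on $\mathbb{P}^1$ that these sections generate. After applying $\sigma(t)^{-1}$, they are regular at $\infty$ and span the fiber there. So $\mathcal{V}$ has rank $2r$, and $\Omega$ gives a nonzero map $\det\mathcal{V}\to\cO(mr)$ with at least $\kappa$ zeros. Since $\mathcal{V}$ is globally generated,
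\[
\dim S\leq h^0(\mathcal{V})=2r+\deg\mathcal{V}\leq2r+mr-\kappa.\qedhere
\]
\end{proof}

From now on $o$ is very general. The same $o$ can be used for all $(m,\lambda,k)$.

\begin{Proposition}\label{smooth}
$\cQ^\reg$ is empty or smooth of pure dimension $mr$. The curves over simple points of $B$ form a dense open subset of it, and $\dim(\cQ\setminus\cQ^\reg)\leq mr-2$.
\end{Proposition}
\begin{proof}
View $f\in\cQ^\reg$ as a section of the bundle over $\mathbb{P}^1$ with fiber $\M$ and transition function $\sigma$. Let $\mathcal{T}$ be the pullback of the vertical tangent bundle. By (C4), it has degree $mr$. By generic smoothness of evaluation at $\infty$, $\mathcal{T}$ is generated by global sections at $\infty$, and hence everywhere. So $h^1(\mathcal{T}(-1))=0$ and $h^0(\mathcal{T}(-1))=mr$. The other claims follow from Lemma \ref{c2} and Proposition \ref{dim}.
\end{proof}

\subsection{Curves over simple points}

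Let $b$ be simple. We call the zeros of $\prod_\chi\chi(b(t))$ \emph{crossings}. Each crossing belongs to one arrow $e$ and determines smooth points $p^\pm\in\Sigma_{e^\pm}$. We omit $p^-$ if $e^-=0$. A \emph{selection} is a set $D$ of crossings, exactly $k_e$ of which belong to $e$, for every $e$. Put
$$
n_D=\sum_D(p^+-p^-)-\sum_{i,j}\lambda_i\,\infty_{i,j}.
$$
This divisor extends uniquely over any finite subscheme $Z\subset B$ supported at $b$.

\begin{Lemma}\label{simple}
Let $u$ be a meromorphic function on $\Sigma_Z$ with
\begin{equation}\label{div}
\operatorname{div}u=n_D\ \text{ as Cartier divisors},\qquad(t^{-\lambda_i}u)(\infty_{i,j})=u^\circ_{i,j}.
\end{equation}
Put $u_e=u_e^\circ\prod(t-t_0)$, where $t_0$ runs over the crossings in $D$ that belong to $e$. These data define a lift $Z\to\cQ$. Every point of $\cQ$ over $b$ arises from a unique pair $(D,u)$, and $D$ determines $u$.
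\end{Lemma}
\begin{proof}
Away from the crossings use (C2). At a crossing, choose $\nu$ with $\langle\chi,\nu\rangle=1$. By (C3), the map is regular exactly when $u^\nu$ and $\chi u^{-\nu}$ are regular and $u^{\nu'}$ is a unit for all $\nu'$ orthogonal to $\chi$. Since $\chi$ has a simple zero, the order of $u$ is either $0$ or $\chi$. The set $D$ records where it is $\chi$. Finally, each $\Sigma_i$ is connected, so (\ref{div}) has at most one solution.
\end{proof}

\section{Vertex functions}

\subsection{The main theorem}

Write $(x)_\infty=\prod_{j\geq0}(1-xq^j)$ and $(x)_d=(x)_\infty/(xq^d)_\infty$. The Mellin--Barnes integrand of $X$ is
\begin{equation}\label{Phi}
\Phi(x)=\left(\frac{(\hbar)_\infty}{(q)_\infty}\right)^{|\dv|}\prod_\chi\frac{(q\chi)_\infty}{(\hbar\chi)_\infty}\prod_\alpha\frac{(\hbar\alpha)_\infty}{(q\alpha)_\infty}.
\end{equation}
At $\hbar=q^{m+1}$ it becomes the rational function
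$$
\Phi_m(x)=\frac{\prod_\chi(q\chi)_m}{(q)_m^{|\dv|}\prod_\alpha(q\alpha)_m}.
$$
Choose a system of positive roots and expand $\Phi_m$ in the region where they are small. Let $[x^\nu]\Phi_m$ denote the coefficient of $x^\nu$. Put $x^\lambda=\prod_{i,j}x_{i,j}^{\lambda_i}$. By $W$-symmetry, $[x^\lambda]\Phi_m$ does not depend on the choice. It is the integral in Theorem \ref{intro2}.

\begin{Theorem}\label{main}
The canonical bundle of $\cQ^\reg$ has a square root, equivariant for the double cover of $\Cq$, whose direct image $\hat\cO$ on $\cQ$ is coherent and Cohen--Macaulay. For this square root, the count (\ref{count}) is
$$
V^!_{m,\lambda}(a)=C_m\,[x^\lambda]\Phi_m,\qquad C_m=(-1)^\delta\,\frac{q^{m(m+1)\dim(G\times\bA)/4}}{(q)_m^{|E|}}.
$$
\end{Theorem}

The square root is constructed, and the theorem is proved, in section \ref{proof}.

\begin{Remark}
All terms contributing to a fixed power $a^k$ in $[x^\lambda]\Phi_m$ have the same sign. So the theorem decides when $\cQ^\reg$ is nonempty. Using only the framing factors in the numerator, we see that $V^!_{m,\lambda}\neq0$ whenever $m(\dv_i-1)\leq\lambda_i\leq m(\dw_i-\dv_i+1)$ for all $i$.
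\end{Remark}

\begin{Example}
Take one vertex with $\dv=2$. We omit overall powers of $q$.

For $\dw=3$ we have $\M=\C^8\times T^*\C^\times$. For $m=2$, $\lambda=3$, $k=(2,2,2)$, the theorem gives
$$
\frac{(1+q)^4}{(q)_2^5}=\frac{1}{(1-q)^9(1-q^2)}.
$$
This accounts for eight linear polynomials and one quadratic polynomial, all with fixed leading coefficients.

For $\dw=4$, $\M$ is the product of $T^*\C^\times$ and the minimal nilpotent orbit closure of $\mathfrak{so}_8$. For $m=1$, $\lambda=2$, $k=(1,1,1,1)$, the theorem gives $(1+4q+q^2)/(1-q)^6$. This is the Hilbert series of $\mathbb{A}^2$ times the cone over $(\mathbb{P}^1)^3$. The threefold $(\mathbb{P}^1)^3$ parametrizes the lines through a point of the projectivized orbit.
\end{Example}

\subsection{Residues and difference equations}

Define $X$ by the stability condition that the framing generates the representation. Let $p\in X^\bA$ be an isolated fixed point at which each tautological bundle has distinct $\bA$-weights. Let $x_p\in T$ be the collection of weights of these bundles at $p$.

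Since $p$ is isolated, exactly $|\dv|$ of the $\chi(x_p)$ are independent of $a$. By stability, they are the edges of a tree rooted at $V_0$, whose other vertices $\square$ are the weight lines. On an edge, $\chi(x_p)$ is $1$ if the arrow of $N$ points away from the root, and $\hbar^{-1}$ otherwise. Let $h_\square\in\Z^{|\dv|}$ be the indicator vector of $\square$ and its descendants. These vectors form a basis. The torus fixed quasimaps based at $p$ are indexed by the degree vectors that increase weakly along the tree, that is, by $d\in\sum_\square\Z_{\geq0}h_\square$. After rescaling each $z_i$ by a power of $-q\hbar^{-1/2}$, the localization formula (\cite{O} section 7, \cite{D} section 5) reads
$$
V(z)|_p=\sum_dz^d\prod_\chi\frac{(\hbar\chi(x_p))_{\langle\chi,d\rangle}}{(q\chi(x_p))_{\langle\chi,d\rangle}}\prod_\alpha\frac{(q\alpha(x_p))_{\langle\alpha,d\rangle}}{(\hbar\alpha(x_p))_{\langle\alpha,d\rangle}}.
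$$
Set $\hbar=q^{m+1}$ and expand in $a$ along a generic cocharacter of $\bA$. The next identity holds coefficient by coefficient.

\begin{Corollary}\label{residue}
We have
$$
V^!_{m,\lambda}(a)=C_m\,x_p^{-\lambda}\,\Phi_m(x_p)\lim_{z\to q^{-\lambda}}\prod_\square\big(1-z^{h_\square}q^{\langle\lambda,h_\square\rangle}\big)\,V(z)|_p.
$$
Consider any linear $q$-difference equation in $z$ and $a$, with Laurent polynomial coefficients, that is satisfied by $\tilde V=x_p^{\log z/\log q}\,\Phi_m(x_p)V(z)|_p$. Then $V^!_{m,\lambda}(a)$, as a function of $z=q^{-\lambda}$ and $a$, satisfies the same equation.
\end{Corollary}
\begin{proof}
The edges of the tree contribute factors $(q)_m$ or $(q^{-m})_m$, so $\Phi_m(x_p)\neq0$. The term of degree $d$ in $V(z)|_p$ specializes to $z^d\Phi_m(q^dx_p)/\Phi_m(x_p)$. Call $\alpha$ positive if $\alpha(x_p)$ is small in our expansion. Summing geometric series gives
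$$
\Phi_m(x_p)V(z)|_p=\sum_\nu\frac{x_p^\nu\,[x^\nu]\Phi_m}{\prod_\square(1-z^{h_\square}q^{\langle\nu,h_\square\rangle})}.
$$
All the denominator factors vanish at $z=q^{-\lambda}$ only for $\nu=\lambda$. With Theorem \ref{main}, this proves the formula.

Now put $z_i=q^{-\lambda_i}e^{s}$. As $s\to0$, $s^{|\dv|}\tilde V$ tends to $V^!_{m,\lambda}(a)$ times a nonzero factor independent of $\lambda$ and $a$. Multiply the difference equation by $s^{|\dv|}$ and pass to the limit.
\end{proof}

\section{Higgs bundles}\label{higgs}

\subsection{Definition}

Let $\cH\to B$ be the stack of torsion-free sheaves $F$ of rank one on $\Sigma$ whose direct images $\mathcal{E}_i$ on $\mathbb{P}^1$ have degree $0$. Equivalently, it parametrizes the $\mu_e$ and Higgs bundles $\phi_i:\mathcal{E}_i\to\mathcal{E}_i(m)$ with eigenvalues $y^\circ_{i,j}$ at $\infty$. Put $\mathcal{E}_0=\cO$ and $\phi_0=0$. Trivializing the lines $F|_{\infty_{i,j}}$ gives an algebraic space $H$ with $\cH=[H/T]$. The torus $\Cq$ acts, with $t$ of weight $q$ and $y$ of weight $q^m$.

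The deformations at the vertex $i$ are governed by $\End\mathcal{E}_i(-1)\to\End\mathcal{E}_i(m-1)$. The obstruction space is dual to $\Hom(F,F(-m-1))$, which vanishes because $\Sigma$ is reduced. So $H$ is smooth of dimension $m\dim(G\times\bA)=\dim B+\delta$. Since $\Sigma$ is reduced and planar, line bundles are dense in each fiber $H_b$, see \cite{AIK} and \cite{Ngo} section 4.16. They form a smooth open set of dimension $\sum_ih^1(\cO_{\Sigma_i}(-1))=\delta$. So $H\to B$ is flat, with reduced local complete intersection fibers.

For $e\in E$, let $\cN_e$ be the cokernel of the operator
$$
g\mapsto\phi_{e^+}g-g\phi_{e^-}+\mu_eg\qquad\text{on }\Hom_{\mathbb{A}^1}(\mathcal{E}_{e^-},\mathcal{E}_{e^+}).
$$
Its determinant is the product of $\chi(b(t))$ over the weights belonging to $e$, and the leading coefficient of this polynomial is a nonzero constant. So $\cN_e$ is a vector bundle on $\cH$. Define
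$$
\cW=\bigotimes_{e\in E}{\textstyle\bigwedge^{k_e}}\cN_e\otimes\bigotimes_{i,j}\big(F|_{\infty_{i,j}}\big)^{-\lambda_i}.
$$

\subsection{Action of line bundles}

Let $\Delta\subset\Sigma$ be the finite subscheme $\prod_\chi\chi(b(t))=0$. Let $\tilde J$ be the group of pairs $(L,\eta)$, where $L$ is a line bundle on $\Sigma$ and $\eta$ is a generator of $L$ along $\Delta$ and at all the $\infty_{i,j}$. Let $J$ be the subgroup where $L$ has degree $0$ on each $\Sigma_i$. It acts on $\cH$ by tensor product. The fiber of $\cW$ at $F$ depends only on the restriction of $F$ to $\Delta$ and the $\infty_{i,j}$, so $\eta$ lifts this action to $\cW$.

Let $\epsilon_{i,j}\in\tilde J$ be $\cO(\infty_{i,j})$, with $\eta=t$ at $\infty_{i,j}$ and $\eta=1$ elsewhere. The ratios $\epsilon_{i,j}/\epsilon_{i,l}$ generate a copy $\Lambda\subset J$ of the coroot lattice of $G$. It meets every component of each fiber $J_b$. Its action on $(\cH,\cW)$ commutes with $\Cq$, because $\lambda$ vanishes on $\Lambda$. On $H$, conjugation by $n\in\Lambda$ changes the action of $q$ by $q^n\in T$.

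For $p$ near $\infty_{i,j}$, let $\gamma_{i,j}(p)\in J$ be $\cO(p-\infty_{i,j})$, with $\eta=t^{-1}/(t^{-1}-t(p)^{-1})$ at $\infty_{i,j}$ and $\eta=1$ elsewhere. It depends regularly on $p$ and is the identity at $p=\infty_{i,j}$. Let $\psi$ be a character of $\tilde J_b$ that has weight $-\lambda_i$ under rescaling $\eta$ at $\infty_{i,j}$, as $\cW$ does. Comparing the generators at $\infty_{i,j}$ gives
\begin{equation}\label{asym}
\psi(\cO(p),1)=(-t(p))^{\lambda_i}\,\psi(\epsilon_{i,j})\,\psi(\gamma_{i,j}(p)).
\end{equation}

Put $\cX=[\cH/\Lambda]$. We descend $\cW$ to $\cX$ by twisting the action of $n\in\Lambda$ by $(u^\circ)^{-n}$. Thus a section of $\cW$ on $\cX$ is a section on $\cH$ on which $\epsilon_{i,j}/\epsilon_{i,l}$ acts by $u^\circ_{i,j}/u^\circ_{i,l}$. Cohomology on $\cX$ means $R\Gamma(\Lambda,R\Gamma(\cH,-))$.

\subsection{The central fiber}

\begin{Lemma}\label{central}
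$Y=H_0/\Lambda$ is an integral proper algebraic space of dimension $\delta$. Its dualizing sheaf is $T$-equivariantly trivial.
\end{Lemma}
\begin{proof}
First, $H$ is separated. Indeed, consider an isomorphism between the generic fibers of two families over a discrete valuation ring. Near each $\infty_{i,j}$ its divisor is a multiple of the special fiber. The multiple is zero, since the trivializations are respected. So it is an isomorphism outside finitely many points, and hence everywhere, as the $\mathcal{E}_i$ are vector bundles on a regular surface.

For $b=0$, each $\Sigma_i$ is a union of $\dv_i$ rational curves that meet only over $t=0$. The trivializations at infinity extend uniquely to $t\neq0$. So the points of $H_0$ are those of the degree zero part of the affine Springer fiber of $t^my^\circ$. By \cite{KL}, that fiber is a union of $\Lambda$-translates of a projective variety. Hence the irreducible components of $H_0$ are proper. They are indexed by multidegrees, so $\Lambda$ permutes them simply transitively, and each meets only finitely many others. This proves the first claim.

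The locus of line bundles in $H$ carries a translation invariant relative volume form. Its complement has codimension at least $2$ in the smooth space $H$. So the form trivializes $\omega_{H/B}$, invariantly under $T$ and $\Lambda$.
\end{proof}

\subsection{Finiteness and duality}

\begin{Proposition}\label{perfect}
Let $\cG$ be a $\Cq$-equivariant vector bundle on $\cX$. Then $R\Gamma(\cX,\cG)$ is represented by a complex of finitely generated graded free $\C[B]$-modules in cohomological degrees $0,\dots,\delta$. Its formation commutes with restriction to finite subschemes of $B$.
\end{Proposition}
\begin{proof}
We use the Harder--Narasimhan stratification of $\cH$. A stratum $S$ is specified by an ordered partition of the points $\infty_{i,j}$ into blocks, for each $i$, and by a degree for each block. Its center, the stack of associated graded objects, has a good moduli space that is proper over $B$ \cite{Ni}. The local cohomology $R\Gamma_S(\cG)$ has a finite filtration whose quotients are the cohomology of perfect complexes on the center, see \cite{TW} section 1 and \cite{HL} sections 1 and 2.1. So $R\Gamma_S(\cG)$ is a graded perfect complex of $\C[B]$-modules.

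An element of $\Lambda$ that is constant on blocks preserves the semistability of the graded pieces. For fixed partitions, such elements shift the degree vectors by a sublattice of finite index. Two strata whose degree vectors differ by such a shift are translates of each other. So only finitely many graded complexes occur as $R\Gamma_S(\cG)$.

Let $U$ run over the open finite unions of strata, and put
$$
\cK=\varinjlim_UR\Gamma(U,\cG)^\vee,
$$
where $\vee$ is the derived dual over $\C[B]$. These $U$ are cofinal among quasicompact open substacks, so $\Lambda$ acts on $\cK$. The derived coinvariants $\cK_\Lambda$ satisfy $(\cK_\Lambda)^\vee=R\Gamma(\cX,\cG)$. By the previous paragraph, the $\Cq$-weights in the cohomology of $\cK$ are bounded below, and the same follows for $\cK_\Lambda$. The derived fiber of $\cK_\Lambda$ at $0$ has linear dual $R\Gamma(Y,\cG)^T$. By Lemma \ref{central}, this is finite dimensional and lies in degrees $0,\dots,\delta$. The graded Nakayama lemma now gives the first claim.

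The structure sheaf of a finite subscheme of $B$ is perfect, so tensoring with it commutes with limits. Since $\cH$ is flat over $B$, the second claim follows.
\end{proof}

Let $\zeta$ denote multiplication by $t$ on $\cN_e$. The coefficients of the polynomial $u_e^\circ\bigwedge^{k_e}(t-\zeta)$ are endomorphisms of $\cW$. We call them the \emph{edge operators}.

\begin{Proposition}\label{dual}
Up to a shift of the $\Cq$-grading, $R\Gamma(\cX,\cW)\cong R\Gamma(\cX,\cW)^\vee[-\delta]$. This isomorphism commutes with the edge operators.
\end{Proposition}
\begin{proof}
By Lemma \ref{central} and Proposition \ref{perfect}, $H^\delta(\cX,\cO)$ is a cyclic graded module. Suppose $\Sigma_b$ is smooth, and let $g$ be the sum of the genera of its components. Then $\delta=g+\operatorname{rank}\Lambda$, and $\Lambda$ acts trivially on $H^g(\cH_b,\cO)=\C$. So $H^\delta(\cX_b,\cO)\neq0$ for general $b$, and $H^\delta(\cX,\cO)$ is free of rank one. The cup product therefore gives a homogeneous map
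$$
R\Gamma(\cX,\cW^\vee)\to R\Gamma(\cX,\cW)^\vee[-\delta].
$$
Its fiber at $0$ is Serre duality on $Y$, so it is an isomorphism.

The involution $(\mathcal{E}_i,\phi_i)\mapsto(\mathcal{E}_i^*,\phi_i^*)$ preserves $b$ and inverts $\Lambda$. It transposes the operator defining $\cN_e$. So it takes $\cN_e$ to $\Ext^1_{\C[t]}(\cN_e,\C[t])$, which the residue identifies with $\cN_e^\vee$, compatibly with $\zeta$. Thus it identifies $\cW$ with $\cW^\vee$ on $\cX$, up to a character of $\Cq$.
\end{proof}

\subsection{Localization formula}

\begin{Proposition}\label{euler}
The $\Cq$-equivariant Euler characteristic of $R\Gamma(\cX,\cW)$ is
$$
[x^\lambda a^k]\ \frac{\prod_\chi\prod_{j=0}^{m-1}(1+q^j\chi)}{(q)_m^r\prod_\alpha(q\alpha)_m}.
$$
\end{Proposition}
\begin{proof}
The $T$-fixed points of $H_0$ are direct sums of line bundles on the components of $\Sigma_0$. They form one free $\Lambda$-orbit. Let $F^0$ be the one for which all these line bundles are trivial. The lower coefficients of $\phi_i$ and $\mu_e$ are coordinates on $H$ at $F^0$, and $\cN_e|_{F^0}=\Hom(V_{e^-},V_{e^+})\otimes\C[t]/t^m$.

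Let $\cG$ be a $\Cq$-equivariant coherent sheaf on $\cX_0$, viewed as a sheaf on $H$. We claim that its Euler characteristic on $\cX_0$ is
\begin{equation}\label{loc}
[x^0]\ \frac{\ch(\cG|_{F^0})}{(q)_m^r\prod_\alpha(q\alpha)_m},
\end{equation}
where the restriction is derived and the character is that of $T\times\Cq$. Both quantities are additive. The support of $\cG$ has finitely many $\Lambda$-orbits of irreducible components. Each component is proper, so it has trivial stabilizer. By induction on the dimension of the support, we may therefore assume that $\cG$ is the locally finite sum of the $\Lambda$-translates of a $T\times\Cq$-equivariant sheaf $\cG'$ with proper support.

By Shapiro's lemma, the Euler characteristic is then the constant term in $x$ of the character of $R\Gamma(H_0,\cG')$. By localization \cite{Th}, this character is a finite sum of rational functions indexed by the points $nF^0$. Expand each of them in the positive roots and take its constant term. Translating $nF^0$ to $F^0$ substitutes $x\mapsto q^{\pm n}x$, which does not change a constant term. The translated terms add up to (\ref{loc}).

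Apply the claim to $\cG=\cW|_{\cX_0}$. On both sides, restriction to $b=0$ divides by $\ch\C[B]$. Cancelling this factor gives the result.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Support}

\begin{Lemma}\label{support}
If $R\Gamma(\cX_b,\cW)\neq0$, then $b$ underlies an admissible curve with base point $o$.
\end{Lemma}
\begin{proof}
Take $\cG=\cW$ in the proof of Proposition \ref{perfect}. Some cohomology group $L$ of the derived fiber of $\cK$ at $b$ has nonzero $\Lambda$-homology for the twisted action. The commutative group $J_b$ acts on $L$ by transposition. Its identity component $J_b^0$ preserves each $U_b$, so $L$ is a union of finite dimensional algebraic representations of $J_b^0$. Decompose $L$ into generalized eigenspaces for $J_b^0$. These are stable under $\Lambda$. Choose one with nonzero homology, and let $\psi$ be its character.

For $n\in\Lambda\cap J_b^0$ we have $\psi(n)=(u^\circ)^n$. Otherwise $n-(u^\circ)^n$ would act invertibly on the eigenspace and by zero on its homology. So $\psi$ extends to $\tilde J_b$, with $\psi(\epsilon_{i,j})=(-1)^{\lambda_i}u^\circ_{i,j}$.

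Define $u(p)=\psi(\cO(p),1)$. This is an invertible regular function on the smooth locus of $\Sigma$, away from $\Delta$ and the $\infty_{i,j}$. By (\ref{asym}), $u\sim u^\circ_{i,j}t^{\lambda_i}$ at $\infty_{i,j}$. Finally put $u_e=u_e^\circ(t-t_0)^{k_e}$, where $t_0$ is any zero of $\prod_\chi\chi(b(t))$.
\end{proof}

By Proposition \ref{dim}, the cohomology of $R\Gamma(\cX,\cW)$ is supported in codimension at least $\delta$ in $B$. By Proposition \ref{perfect}, it is a free complex of length at most $\delta$. The acyclicity lemma therefore shows that its dual is a free resolution of a graded module
$$
M=H^0\big(R\Gamma(\cX,\cW)^\vee\big),
$$
and that $M$ is zero or Cohen--Macaulay of pure dimension $mr$. By Proposition \ref{dim} again, simple points are dense in the support of $M$. For a finite subscheme $Z\subset B$,
\begin{equation}\label{rep}
\Hom(M,\cO_Z)=H^0(\cX_Z,\cW).
\end{equation}

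\subsection{Comparison over simple points}

Let $b$ be simple. Over the formal neighborhood of $b$, $\cN_e$ is the sum of the lines $\Hom(F|_{p^-},F|_{p^+})$ over the crossings belonging to $e$. So $\cW$ is a sum of line bundles indexed by selections:
$$
\cW=\bigoplus_D\cW_D,\qquad\cW_D=\bigotimes_p(F|_p)^{n_p}\quad\text{where }n_D=\sum_pn_p\,p.
$$
The summands are the joint eigenspaces of the edge operators. The completion of $M$ at $b$ splits accordingly as $\bigoplus_DM_D$.

\begin{Lemma}\label{generic}
If (\ref{div}) has no solution on $\Sigma_b$, then $M_D=0$. If it has a solution $u$, then $M_D$ is isomorphic to a regular quotient ring of $\hat\cO_{B,b}$. In that case $\gamma_{i,j}(p)$ acts on the fiber of $M_D$ by $t(p)^{-\lambda_i}u(p)/u^\circ_{i,j}$.
\end{Lemma}
\begin{proof}
We argue in four steps.

\emph{Step 1. A nonzero $\theta\in H^0(\cX_b,\cW_D)$ vanishes nowhere.} Let $\tilde\Sigma$ be the normalization of the nodal curve $\Sigma_b$. Every torsion-free sheaf of rank one is obtained from a line bundle $\tilde F$ on $\tilde\Sigma$ by choosing, at each node, a line in the sum of the two fibers of $\tilde F$. Fix a multidegree $d$, and normalize the Poincar\'e bundle at one point of each component. These choices form a connected smooth projective variety $P_d$, an iterated $\mathbb{P}^1$-bundle over $\operatorname{Pic}^d(\tilde\Sigma)$, which maps to $\cH_b$. The pullback of $\cW_D$ to $P_d$ is algebraically trivial. So $\theta$ vanishes either everywhere or nowhere on $P_d$. The images of the $P_d$ cover the reduced stack $\cH_b$, and $\Lambda$ permutes them transitively. This proves the claim. It follows that $h^0(\cX_b,\cW_D)\leq1$, so $M_D$ is cyclic by (\ref{rep}).

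\emph{Step 2. A nowhere vanishing $\theta\in H^0(\cX_Z,\cW_D)$ gives a solution of (\ref{div}) over $Z$.} Fix a line bundle $F_0\in\cH(Z)$. Consider the Abel map
$$
\Sigma_{i,Z}\to\cH_Z,\qquad p\mapsto F_0\otimes I_p(\infty_{i,1}),
$$
where $I_p$ is the ideal sheaf of $p$. It pulls $\cW_D$ back to $\cO(-n_D)$. So it pulls $\theta$ back to a function $u_i$ whose divisor is the part of $n_D$ on $\Sigma_i$. The images of $\infty_{i,j}$ and $\infty_{i,1}$ differ by $\epsilon_{i,j}/\epsilon_{i,1}$. Hence the leading coefficients of $u_i$ at these points have ratio $u^\circ_{i,j}/u^\circ_{i,1}$. After rescaling each $u_i$, we obtain (\ref{div}).

\emph{Step 3. A solution $u$ on $\Sigma_b$ gives a section.} Up to a constant line,
$$
\cW_D|_F=\det R\Gamma(F)\otimes\det R\Gamma(F(-n_D))^{-1}.
$$
The isomorphism $u:F\to F(-n_D)$ gives a nonzero vector $\theta_u(F)$ in this line, for $F$ of any degree. Since $u$ acts on $F(p)/F$ by $u(p)$, the element $(\cO(p),1)$ multiplies $\theta_u$ by $u(p)$. These elements generate $\tilde J_b$. By (\ref{asym}), $\theta_u$ is a section on $\cX_b$, and $\gamma_{i,j}(p)$ acts on it as claimed.

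\emph{Step 4. Regularity.} Suppose $M_D\neq0$, and write $M_D=\cO_{Z_D}$ using Step 1. Let $f\in\cQ^\reg$ be the point given by Step 2 and Lemma \ref{simple}. By (\ref{rep}), Step 2, and Lemma \ref{simple}, every tangent vector to $Z_D$ lifts to $T_f\cQ$. This space has dimension $mr$ by Proposition \ref{smooth}. Since $\dim Z_D=mr$, the scheme $Z_D$ is regular.
\end{proof}

\subsection{Construction of the sheaf}

\begin{Lemma}\label{module}
$M$ is a graded $\C[\cQ]$-module, and its restriction to $\cQ^\reg$ is a line bundle.
\end{Lemma}
\begin{proof}
Since $(y,\mu,u)$ are \'etale coordinates at $o$, the ring $\C[\cQ]$ is generated over $\C[B]$ by the coefficients of $u_e(t)$ and the Taylor coefficients of $t^{-\lambda_i}u_i/u^\circ_{i,j}$ at $\infty_{i,j}$. Let the former act on $M$ by the edge operators. Let the latter act by the Taylor coefficients of the action of $\gamma_{i,j}(p)$, viewed as a point of $J$ over $\C[B][[t(p)^{-1}]]$. These operators commute, are $\C[B]$-linear, and are homogeneous of the right degrees.

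Let $b$ be simple. By Lemmas \ref{simple} and \ref{generic}, the fiber of $M$ at $b$ is a sum of lines indexed by the points $f\in\cQ$ over $b$. On the line indexed by $f$, each generator acts by its value at $f$. So every relation among the generators acts by zero on these fibers. By Lemma \ref{generic}, $M$ is generically locally free on its reduced support. It also has no embedded primes. Hence every relation acts by zero on $M$.

Thus $M$ is a Cohen--Macaulay $\C[\cQ]$-module of dimension $mr$. It is therefore locally free on the smooth scheme $\cQ^\reg$. Its fibers over simple points are lines, and those points are dense by Proposition \ref{smooth}.
\end{proof}

\subsection{Comparison of characters}

Let $\mathcal{L}$ be the line bundle of Lemma \ref{module}. The complement of $\cQ^\reg$ has dimension at most $mr-2$ and $M$ is Cohen--Macaulay, so
$$
M=H^0(\cQ^\reg,\mathcal{L}).
$$
By Proposition \ref{dual}, we can shift the grading of $M$ by a half-integer so that there is a graded isomorphism
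\begin{equation}\label{selfdual}
M\cong\Ext^\delta_{\C[B]}(M,\omega_B).
\end{equation}

This isomorphism is $\C[\cQ]$-linear. Indeed, it commutes with the edge operators, so at a simple point it respects the summands $M_D$. Each $M_D$ is cyclic, so an element of $\C[\cQ]$ acts on $M_D$ and on its dual by one and the same element of $\hat\cO_{B,b}$. Linearity at simple points suffices, because $M$ has no embedded primes.

The support of $M$ in $\cQ$ is finite over $B$. By Grothendieck duality, the right side of (\ref{selfdual}) restricts to $\mathcal{L}^{-1}\otimes K_{\cQ^\reg}$. Hence $\mathcal{L}^2\cong K_{\cQ^\reg}$ equivariantly. We take $\mathcal{L}$ as the square root, so that $\hat\cO$ is the sheaf associated to $M$. This proves the first assertion of Theorem \ref{main}.

Up to a shift of the grading, $R\Gamma(\cX,\cW)=M[-\delta]$. So Proposition \ref{euler} gives, for some $n\in\frac12\Z$,
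\begin{equation}\label{final}
\ch M=q^n\,(-1)^\delta\,q^{m(m+1)\dim(G\times\bA)/4}\ [x^\lambda a^k]\ \frac{\prod_\chi\prod_{j=1}^{m}\big(1+q^{j-(m+1)/2}\chi\big)}{(q)_m^r\prod_\alpha(q\alpha)_m}.
\end{equation}
By (\ref{selfdual}), the substitution $q\mapsto q^{-1}$ multiplies the rational function $\ch M$ by $(-1)^{mr}$. It has the same effect on the right side of (\ref{final}) with $q^n$ removed. To see this, note that the numerator is invariant, that each of the $mr$ factors $q^{j/2}/(1-q^j)$ changes sign, and that each factor $q^j/((1-q^j\alpha)(1-q^j\alpha^{-1}))$ is invariant. Therefore $n=0$, unless both sides of (\ref{final}) vanish.

Multiply (\ref{final}) by $(-q^{(m+1)/2})^{|k|}a^k$ and sum over $k$. The numerator becomes $\prod_\chi(q\chi)_m$, and we obtain $V^!_{m,\lambda}(a)=C_m[x^\lambda]\Phi_m$. \qed

\begin{thebibliography}{99}
\bibitem{Ag} M. Aganagic, \emph{Knot categorification from mirror symmetry, part III: string theory origin}, arXiv:2611.38377.
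\bibitem{AFO} M. Aganagic, E. Frenkel, A. Okounkov, \emph{Quantum $q$-Langlands correspondence}, Trans. Moscow Math. Soc. 79 (2018).
\bibitem{AO} M. Aganagic, A. Okounkov, \emph{Elliptic stable envelopes}, J. Amer. Math. Soc. 34 (2021).
\bibitem{AOBethe} M. Aganagic, A. Okounkov, \emph{Quasimap counts and Bethe eigenfunctions}, Mosc. Math. J. 17 (2017).
\bibitem{AIK} A. Altman, A. Iarrobino, S. Kleiman, \emph{Irreducibility of the compactified Jacobian}, in Real and Complex Singularities (Oslo, 1976).
\bibitem{Ar} D. Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. 18 (2011).
\bibitem{BFM} R. Bezrukavnikov, M. Finkelberg, I. Mirkovi\'c, \emph{Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices}, Compos. Math. 141 (2005).
\bibitem{BD} T. M. Botta, H. Dinkins, \emph{Vertex functions for bow varieties and their mirror symmetry}, arXiv:2507.13219.
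\bibitem{BR} T. M. Botta, R. Rim\'anyi, \emph{Bow varieties: stable envelopes and their 3d mirror symmetry}, arXiv:2308.07300.
\bibitem{BFN} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem{BFN2} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Coulomb branches of 3d $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. 23 (2019).
\bibitem{CHZ} S. Cremonesi, A. Hanany, A. Zaffaroni, \emph{Monopole operators and Hilbert series of Coulomb branches of 3d $\mathcal N=4$ gauge theories}, arXiv:1309.2657.
\bibitem{Dflag} H. Dinkins, \emph{3d mirror symmetry of the cotangent bundle of the full flag variety}, Lett. Math. Phys. 112 (2022).
\bibitem{D} H. Dinkins, \emph{On the vertex functions of type $A$ quiver varieties}, arXiv:2308.05094.
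\bibitem{DKK} H. Dinkins, I. Karpov, V. Krylov, \emph{The quantum Hikita conjecture via quasimaps}, arXiv:2608.16746.
\bibitem{Ga} D. Gaiotto, \emph{S-duality of boundary conditions and the geometric Langlands program}, arXiv:1609.09030.
\bibitem{HL} D. Halpern-Leistner, \emph{The equivariant Verlinde formula on the moduli of Higgs bundles}, arXiv:1608.01754.
\bibitem{Hi} N. Hitchin, \emph{Higgs bundles and characteristic classes}, in Arbeitstagung Bonn 2013, Progr. Math. 319 (2016).
\bibitem{KL} D. Kazhdan, G. Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988).
\bibitem{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem{Ni} N. Nitsure, \emph{Moduli space of semistable pairs on a curve}, Proc. London Math. Soc. 62 (1991).
\bibitem{O} A. Okounkov, \emph{Lectures on $K$-theoretic computations in enumerative geometry}, IAS/Park City Math. Ser. 24 (2017).
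\bibitem{SZ} A. Smirnov, Z. Zhou, \emph{3d mirror symmetry and quantum $K$-theory of hypertoric varieties}, Adv. Math. 395 (2022).
\bibitem{TW} C. Teleman, C. Woodward, \emph{The index formula for the moduli of $G$-bundles on a curve}, Ann. of Math. 170 (2009).
\bibitem{Th} R. W. Thomason, \emph{Une formule de Lefschetz en $K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. 68 (1992).
\end{thebibliography}

\end{document}
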